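\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[authoryear]{natbib}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\law}{\mathcal{L}}
\newcommand{\Wass}{\mathcal{W}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Berry--Esseen and Wasserstein bounds in Selberg's central limit theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
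We prove a general error bound in the normal approximation of $\log\zeta(\frac12+it)$, with $t$ uniform on $[T,2T]$.
It gives the rate $(\log\log T)^{-1/2}$ uniformly over convex subsets of the plane, which removes the powers of $\log\log\log T$ from the bounds of Selberg and Tsang.
It also gives a local limit theorem on discs whose radius grows arbitrarily slowly.
We obtain the same rate in every Wasserstein distance of finite order for the real and imaginary parts.
All results are unconditional. The proof expands smooth test functions to an order that depends on the size of the primes, and matches moments with a sum of independent random variables.
Finally, we show that a faster rate for $\log|\zeta|$ would force almost all zeros to lie within $o(1/\log T)$ of the critical line.

\section{Introduction}

For $T\geq100$ and $\tau$ uniformly distributed on $[T,2T]$, put
\[
W=\log\zeta(\tfrac12+i\tau),\qquad \lambda=\log\log T,
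\]
where the logarithm is defined by continuous variation along the horizontal line from $+\infty$.
Let $Z$ be a complex random variable whose real and imaginary parts are independent with law $N(0,\lambda/2)$.
Selberg's central limit theorem states that $W/\sqrt\lambda$ converges in distribution to the law of $Z/\sqrt\lambda$.
It goes back to \citet{Se46}. See \citet{Bo10}, \citet{Ra11}, \citet{RS17} and \citet{AB23} for other proofs and extensions.

We are concerned with the rate of convergence. \citet{Ts84} and \citet{Se92} proved that
\begin{equation}\label{old}
\begin{split}
\sup_{x}|\P(\Re W\leq x)-\P(\Re Z\leq x)|&\leq C(\log\lambda)^2/\sqrt\lambda,\\
\sup_{x}|\P(\Im W\leq x)-\P(\Im Z\leq x)|&\leq C(\log\lambda)/\sqrt\lambda.
\end{split}
\end{equation}
\citet{Ro22} obtained the first of these rates in the bounded Lipschitz distance, including a multivariate version.
To our knowledge, \eqref{old} has not been improved, and it has remained open whether the Berry--Esseen rate $1/\sqrt\lambda$, the reciprocal of the standard deviation, holds.

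The factors $\log\lambda$ have the following source. One approximates $W$ by a sum over the primes up to $T^{1/K}$, of which about $K$ moments can be computed. To determine the law of that sum one takes $K$ to be a power of $\lambda$, and the approximation error is then a power of $\log K$.
We keep $K$ bounded instead. Our main result, Theorem \ref{t1}, says that the laws of $W$ and $Z$ agree down to a resolution that does not depend on $T$. The rate $1/\sqrt\lambda$ is a consequence.

Our plan is taken from the work of \citet{Fa19} on locally dependent sums, which builds on \citet{Ri09}.
There, expectations of smooth functions are expanded, the expansion is matched with that of a sum of independent random variables, and the resulting bound in Zolotarev's ideal metric is converted to a Wasserstein bound. A known result for independent sums then finishes the proof.
Here a random Euler product supplies the independent sum. The large primes, for which few moments match, cost only a bounded amount in an ideal metric, so they need not be discarded.
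To pass from Wasserstein distances to probabilities of sets, we prove that each error remains bounded on average when the prime sum is restricted to lie near the boundary of the set.

Several number-theoretic devices below are borrowed.
Splitting the primes into blocks with truncated exponential series of varying degree is due to \citet{RS15} and \citet{Ha13}.
Polynomial approximations of events for prime sums, inserted into twisted moments of $\zeta$, were used by \citet{ABR20} and \citet{AB23} to study large values. These two papers are the closest to ours in technique.
Moving to the critical line from a point with no zeros to its right is the method of \citet{Se46}, and \citet{RS17} used a mollified second moment to prove the central limit theorem.

Section 2 states the general bound and the Wasserstein bound, gives two applications, and discusses sharpness. All proofs are in Section 3.
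The letters $p$ and $\rho=\beta+i\gamma$ denote primes and nontrivial zeros of $\zeta$, the latter counted with multiplicity. The constants $c,C>0$ never depend on $T$ or on the sets considered, and their values may change between occurrences.

\section{Main results}

\subsection{A general bound and a Wasserstein bound}

For a nonempty closed set $\Gamma\subset\C$, define
\begin{equation}\label{defb}
v(z)=\frac1{1+\dist(z,\Gamma)},\qquad b(\Gamma)=\sup_{z\in\C}\E\, v^4(z+Z).
\end{equation}
Roughly, $b(\Gamma)$ is the largest Gaussian measure of a translate of the unit neighborhood of $\Gamma$.

\begin{theorem}\label{t1}
There is an absolute constant $C$ such that, for all $T\geq100$ and all Borel sets $A\subset\C$ with nonempty boundary,
\[
|\P(W\in A)-\P(Z\in A)|\leq C\,b(\partial A).
\]
\end{theorem}

For laws $\mu,\nu$ on $\mathbb R$, let $\Wass_q(\mu,\nu)$ be the infimum of $(\E|X-Y|^q)^{1/q}$ over all couplings with $X\sim\mu$ and $Y\sim\nu$.

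\begin{theorem}\label{t2}
For every $q\geq1$ there is a constant $C_q$ such that, for all $T\geq100$ and $\theta\in\mathbb R$,
\[
\Wass_q\Big(\law\Big(\frac{\Re(e^{-i\theta}W)}{\sqrt{\lambda/2}}\Big),N(0,1)\Big)\leq\frac{C_q}{\sqrt\lambda}.
\]
\end{theorem}

\begin{remark}
Equivalently, each of $\log|\zeta(\frac12+i\tau)|$ and $\arg\zeta(\frac12+i\tau)$ can be coupled with an $N(0,\lambda/2)$ variable so that the difference is bounded in $L^q$, uniformly in $T$.
\end{remark}

\subsection{Applications}

\subsubsection{Convex sets}

\begin{corollary}\label{c1}
We have
\[
\sup_{A\subset\C\ \mathrm{convex,\ Borel}}|\P(W\in A)-\P(Z\in A)|\leq\frac{C}{\sqrt{\log\log T}}.
\]
\end{corollary}

Taking half-planes removes the factors $(\log\lambda)^2$ and $\log\lambda$ from \eqref{old}.

\subsubsection{Local limit theorem}

\begin{corollary}\label{c2}
Uniformly in $z\in\C$ and $R\geq1$,
\begin{equation}\label{local}
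\P(|W-z|\leq R)=\P(|Z-z|\leq R)+O(R/\lambda).
\end{equation}
Hence, if $R\to\infty$, $R=o(\sqrt\lambda)$ and $|z|=O(\sqrt\lambda)$, then
\[
\P(|W-z|\leq R)\sim\frac{R^2}{\lambda}e^{-|z|^2/\lambda}.
\]
Moreover, there is an absolute constant $R_0$ such that $c/\lambda\leq\P(|W-z|\leq R_0)\leq C/\lambda$ for all large $T$ and all $|z|\leq\sqrt\lambda$.
\end{corollary}

\begin{remark}
\citet{KN12} showed that a version of the moment conjectures of \citet{KS00} implies local estimates for $W$ on arbitrarily small discs, and hence that the values $\zeta(\frac12+it)$ are dense in $\C$.
Corollary \ref{c2} gives the predicted order of magnitude unconditionally, for one fixed radius. It does not reach small radii and does not prove denseness.
\end{remark}

\subsection{On the sharpness of the rate}

We do not claim that $1/\sqrt\lambda$ is the true order of the error; random matrix heuristics suggest a smaller one. However, any improvement has consequences for the zeros. Let
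\[
d_T=\sup_x|\P(\Re W\leq x)-\P(\Re Z\leq x)|,\qquad
\mu_T=\frac1T\sum_{T<\gamma\leq2T,\ \beta>1/2}(\beta-\tfrac12).
\]

\begin{proposition}\label{sharp}
We have $\mu_T\leq C(\sqrt\lambda\,d_T)^{1/2}+C(\log T)/T$.
\end{proposition}

\begin{remark}
Thus $d_T=o(1/\sqrt\lambda)$ would give $\mu_T\to0$, and so all but a vanishing proportion of the zeros would satisfy $|\beta-\frac12|=o(1/\log T)$. As far as we know, this is open. Selberg's bound is $\mu_T=O(1)$; see Theorem 9.24 of \citet{Ti86}.
\end{remark}

\section{Proofs}

Write $L=\log T$. We may assume that $T$ is large. For bounded $T$, Theorem \ref{t1} follows from \eqref{blow} below and Theorem \ref{t2} from \eqref{crude}.

\subsection{Preliminaries}

\subsubsection{Known results}

For an integer $q\geq2$, let $\mathcal F_q$ be the class of $f\in C^{q-1}(\mathbb R)$ such that $f^{(q-1)}$ is $1$-Lipschitz. Zolotarev's ideal metric is $\mathcal Z_q(\mu,\nu)=\sup_{f\in\mathcal F_q}|\int f\,d\mu-\int f\,d\nu|$.

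\begin{lemma}[Theorem 3.1 of \citet{Ri09}]\label{rio}
If $\mu$ and $\nu$ are laws on $\mathbb R$ with finite $q$th moments, then $\Wass_q(\mu,\nu)\leq C_q\mathcal Z_q(\mu,\nu)^{1/q}$.
\end{lemma}

\begin{lemma}[Theorem 1.1 of \citet{Bob18}]\label{bob}
If $\xi_1,\dots,\xi_n$ are independent and centered with $\sum\E\xi_i^2=1$, then $\Wass_q(\law(\sum\xi_i),N(0,1))\leq C_q(\sum\E|\xi_i|^{q+2})^{1/q}$.
\end{lemma}

The twisted second moment below goes back to Selberg. We state it with a weaker error term than in the reference.

\begin{lemma}[Lemma 4 of \citet{RS17}]\label{twist}
For coprime positive integers $m,n\leq T$ and $\frac12+\frac1L\leq\sigma\leq\frac34$,
\[
\E\Big[\Big(\frac mn\Big)^{i\tau}|\zeta(\sigma+i\tau)|^2\Big]
=\frac{\zeta(2\sigma)}{(mn)^\sigma}+\frac{\zeta(2-2\sigma)}{(mn)^{1-\sigma}}\,\E\Big(\frac\tau{2\pi}\Big)^{1-2\sigma}+O(mnT^{-2/5}).
\]
\end{lemma}

We also use three classical facts from \citet{Ti86}: Theorem 4.11 with the convexity bound, the Hadamard product with Stirling's formula, and Theorem 9.6(B). Uniformly for $\frac12\leq\Re s\leq10$ and $T-30\leq t=\Im s\leq2T+30$,
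\begin{gather}
\zeta(s)=\sum_{n\leq T}n^{-s}+O(T^{-1/2}),\qquad \zeta(s)=O(T^{3/10}),\label{afe}\\
\Re\frac{\zeta'}\zeta(s)=\sum_\rho\Re\frac1{s-\rho}+O(L),\qquad
\Big(\frac{\zeta'}\zeta\Big)'(s)=-\sum_\rho\frac1{(s-\rho)^2}+O(1),\label{had}\\
|\log\zeta(\tfrac12+it)|\leq CL+\sum_{|t-\gamma|\leq1}\log\frac1{|t-\gamma|}.\label{crude}
\end{gather}
The sum in \eqref{crude} has $O(L)$ terms.

\subsubsection{Moment matching}

Let $\T$ be the set of sequences $x=(x_p)$ with $|x_p|=1$, and extend $x_n$ completely multiplicatively. A \emph{polynomial} is a finite sum $G=\sum_{(m,n)=1}c_{m,n}x_m\bar x_n$. The norm $|G|_*=\sum|c_{m,n}|mn$ is submultiplicative. We call $G$ \emph{short} if $|G|_*\leq T^{1/100}$.

We use two laws on $\T$. Under $\E_T$ we take $x_p=p^{-i\tau}$ and $\zeta_*(w)=\zeta(w+i\tau)$. Under $\E_X$ the $x_p$ are independent and uniform on the circle, and for $\Re w>\frac12$,
\[
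\zeta_*(w)=\sum_n x_nn^{-w}=\prod_p(1-x_pp^{-w})^{-1},
\]
both sides converging in $L^2$. The notation $\|\cdot\|_r$ always refers to $\E_X$.

\begin{lemma}\label{transfer}
Let $G$ be short, $\frac12+\frac1L\leq\Re w\leq10$ and $|\Im w|\leq30$. Then
\[
\E_TG=\E_XG+O(T^{-1/20}),\qquad \E_T[\zeta_*(w)G]=\E_X[\zeta_*(w)G]+O(T^{-1/20}).
\]
If moreover $G\geq0$ on $\T$, then
\begin{equation}\label{onesided}
\E_T[|\zeta_*(w)|^2G]\leq\E_X[|\zeta_*(w)|^2G]+O(T^{-1/20}).
\end{equation}
\end{lemma}

\begin{proof}
For $m\neq n$ we have $|\E(n/m)^{i\tau}|\leq C\min(m,n)/T$. So $\E_TG=\E_XG+O(|G|_*/T)$ for every polynomial. Together with \eqref{afe}, the same estimate gives the second claim with error $O(|G|_*T^{-1/2})$.

For \eqref{onesided}, shift $\tau$ by $\Im w$ and rotate each $x_p$ accordingly. By \eqref{afe} this costs $O(|G|_*T^{-2/5})$, so we may take $w=\sigma$ real.
Suppose first that $\sigma\leq\frac34$, and apply Lemma \ref{twist} to each monomial.
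The first main term equals $\E_X[|\zeta_*(\sigma)|^2x_m\bar x_n]$.
The numbers $(mn)^{\sigma-1}$ are the Fourier coefficients of a probability measure on $\T$, namely the product of the Poisson kernels with radii $p^{\sigma-1}$. Hence $\sum c_{m,n}(mn)^{\sigma-1}\geq0$. Since $\zeta(2-2\sigma)<0$, the second main terms have a nonpositive sum and can be dropped.

If $\sigma>\frac34$, let $D=\sum_{n\leq T^{1/4}}x_nn^{-\sigma}$. Under both laws, $\E|\zeta_*(\sigma)-D|^2\leq CT^{-1/8}$ and $\E|D|^2\leq C$. For $\E_T$ this follows from \eqref{afe} and the mean value theorem for Dirichlet polynomials. So we may replace $\zeta_*$ by $D$ at a cost $O(T^{-1/16}|G|_*)$. Finally, the polynomial $|D|^2G$ has norm at most $CT^{5/8}|G|_*$, and the first estimate of the proof applies to it.
\end{proof}

\subsubsection{Blocks of primes}

Fix an integer $q\geq2$; for Theorem \ref{t1} we take $q=4$. From now on, constants may depend on $q$. Let $j_0$ be a large integer depending only on $q$, and put
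\[
J=\lfloor\tfrac34\log_2L\rfloor,\qquad y_j=T^{2^{-j}},\qquad k_j=2\lceil2^{j/4}\rceil.
\]
For $j_0\leq j<J$, let $\mathcal P_j$ be the set of primes in $(y_{j+1},y_j]$. Let $\mathcal P_J$ be the set of all primes up to $y_J$. By Mertens' theorem,
\[
\sum_{p\in\mathcal P_j}\frac1p\leq Cj,\qquad \sum_{p\in\mathcal P_J}\frac1p=\frac\lambda4+O(1).
\]
Note also that $k_J\geq L^{3/16}$. Define
\[
P_j(w)=\sum_{p\in\mathcal P_j}\sum_{\nu=1}^{k_j}\frac{x_p^\nu}{\nu p^{\nu w}},\qquad S_j(w)=\sum_{l=j}^JP_l(w),\qquad S_{J+1}=0.
\]
We omit the argument when $w=\frac12$, and write $S=S_{j_0}$. Since $k_j$ is even, the following are polynomials:
\[
r_j=8(1+|P_j|^4)\frac{|P_j|^{k_j}}{k_j!},\qquad \Lambda=\prod_{j=j_0}^J(1+r_j),\qquad\Lambda'=\prod_{j=j_0}^{J-1}(1+r_j).
\]

Let $\Re w\geq\frac12-2/\log y_j$. Under $\E_X$, the terms of $P_j(w)$ belonging to different primes are independent, centered and bounded by $Cp^{-1/2}$. Hoeffding's inequality gives, for $r\geq1$,
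\begin{equation}\label{hoef}
\|P_j(w)\|_r\leq C\sqrt{rj},\qquad\E_Xe^{r|P_j(w)|}\leq4e^{Cr^2j}.
\end{equation}
Since $k!\geq(k/e)^k$ and $j/k_j\to0$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{rem}
\Big\|(1+|P_j(w)|^4)e^{2|P_j(w)|}\frac{|P_j(w)|^{k_j}}{k_j!}\Big\|_r\leq C_re^{-k_j}.
\end{equation}
In particular, $\|\Lambda\|_r\leq C_r$ and $\|\Lambda-\Lambda'\|_r\leq C_re^{-k_J}$.

For $\Re w\geq0$ we have $|P_l(w)|_*\leq y_l^{2k_l}$. Every polynomial to which we apply Lemma \ref{transfer} is a product of boundedly many factors. Each factor is $\Lambda$, one of $P_j(w)$ and $S-S_j$, one of the polynomials $\mathcal T_j\varphi$, $H$ and $M_j(w)$ defined below, or a conjugate of these. In $\mathcal T_j\varphi$, the derivatives of $\varphi$ will be uniformly bounded. Such a product has norm at most
\[
C\prod_{l=j_0}^Jy_l^{C_1k_l^2}\leq CT^{C_22^{-j_0/2}},
\]
where $C_1$ and $C_2$ depend on $q$ but not on $j_0$. We take $j_0$ so large that all these products are short.

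\subsubsection{Expansion of smooth functions}

We identify $\C$ with $\mathbb R^2$, and write $|D^\ell\varphi|$ for the norm of the $\ell$th derivative as a multilinear form. Call $u:\C\to(0,\infty)$ \emph{moderate} if
\[
u(z+z')\leq(1+|z'|)^4u(z)\quad\text{for all }z,z'.
\]
Constants are moderate, and so are $v^2$ and $v^4$ for $v$ as in \eqref{defb}.

For a smooth $\varphi:\C\to\mathbb R$, expand $(z_j,\dots,z_J)\mapsto\varphi(z_j+\dots+z_J)$ at the origin. Keep the terms that have degree less than $k_l$ in $z_l\in\mathbb R^2$ for every $l$, and substitute $z_l=P_l$. Denote the resulting polynomial by $\mathcal T_j\varphi$, with $\mathcal T_{J+1}\varphi=\varphi(0)$.

\begin{lemma}\label{taylor}
If $u$ is moderate and $|D^\ell\varphi|\leq u$ for all $\ell\geq k_j$, then everywhere on $\T$,
\[
|\varphi(S_j)-\mathcal T_j\varphi|\leq u(S_j)\Big\{\prod_{l=j}^J(1+r_l)-1\Big\}.
\]
\end{lemma}

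\begin{proof}
Let $\mathcal R_l$ be the operator that takes the Taylor remainder of order $k_l$ in $z_l$. These operators commute, and the truncation is $\prod_l(1-\mathcal R_l)$.
Let $I$ be a nonempty set of indices. By the integral form of the remainder, $\prod_{l\in I}\mathcal R_l$ applied to our function is an average, over $\theta_l\in[0,1]$, of
\[
\Big(\prod_{l\in I}k_l!\Big)^{-1}D^{\ell}\varphi\Big(S_j-\sum_{l\in I}\theta_lP_l\Big),\qquad\ell=\sum_{l\in I}k_l,
\]
evaluated at $k_l$ copies of $P_l$ for each $l\in I$. As $u$ is moderate and $(1+x)^4\leq8(1+x^4)$, this is at most $u(S_j)\prod_{l\in I}r_l$ in absolute value. Sum over $I$.
\end{proof}

Fix a Schwartz probability density $\kappa$ on $\C$ whose characteristic function is supported in the disc of radius $\frac12$. Fourier inversion gives $|D^\ell\kappa(z)|\leq C(1+|z|)^{-10}$ uniformly in $\ell\geq0$, because the factor $2^{-\ell}$ absorbs all powers of $\ell$. Therefore, if $u$ is moderate, so is $u*\kappa$, and
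\begin{equation}\label{smooth}
u*\kappa\geq cu,\qquad|D^\ell(u*\kappa)|\leq Cu\quad(\ell\geq0),
\end{equation}
with absolute constants.

\subsection{Proof of Theorem \ref{t1}}

The proof has four steps. We compare the independent sum with $Z$, construct a polynomial majorant of $v^4(S)$, use it to bound the difference between $\log\zeta$ and $S$, and then apply the expansion.
In the first three steps $\Gamma$ is any nonempty closed set, $v$ is as in \eqref{defb}, and $b=b(\Gamma)$. Centering $z+Z$ at a point of $\Gamma$ shows that
\begin{equation}\label{blow}
b\geq c/\lambda.
\end{equation}

\subsubsection{The sum of independent random variables}

\begin{lemma}\label{model}
We have $\sup_z\E_Xv^4(z+P_J)\leq Cb$. If $|D^2\varphi|+|D^3\varphi|\leq v^4$, then $|\E_X\varphi(S)-\E\varphi(Z)|\leq Cb$.
\end{lemma}

\begin{proof}
Write $S=\sum_{p\leq y_{j_0}}Y_p$, grouping the terms by primes. Under $\E_X$ the $Y_p$ are independent, with
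\[
\E Y_p=\E Y_p^2=0,\qquad\E|Y_p|^2=p^{-1}+O(p^{-2}),\qquad|Y_p|\leq Cp^{-1/2}.
\]
Let $N_p$ be independent centered Gaussian vectors in $\mathbb R^2$ with the same covariances, which are multiples of the identity. If $|D^3g|\leq Cv^4$, then Taylor's formula and the moderation of $v^4$ give
\begin{equation}\label{swap}
|\E g(z+Y_p)-\E g(z+N_p)|\leq Cp^{-3/2}v^4(z)\leq Cp^{-3/2}\E v^4(z+N_p).
\end{equation}

A \emph{hybrid} is a sum that contains either $Y_p$ or $N_p$ for each $p$ in a given range. Let $b^*\leq1$ be the supremum of $\E v^4(z+V)$ over $z\in\C$ and all hybrids $V$ on the range $p_0<p\leq y_J$. Take $g=v^4*\kappa$ and replace the $Y_p$ in $V$ one at a time. By \eqref{smooth} and \eqref{swap},
\[
b^*\leq C\sup_z\E v^4\Big(z+\sum_{p_0<p\leq y_J}N_p\Big)+Cb^*\sum_{p>p_0}p^{-3/2}.
\]
Choose an absolute constant $p_0$ for which the last term is at most $b^*/2$. The Gaussian sum has second absolute moment in $[\lambda/5,\lambda]$, so its density is at most five times that of $Z$. Hence $b^*\leq Cb$. By conditioning, the same bound holds for hybrids on any larger range. This proves the first claim.

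Replacing all the $Y_p$ now gives $|\E_X\varphi(S)-\E\varphi(Z')|\leq Cb$, where $Z'=\sum_{p\leq y_{j_0}}N_p$. Here
\begin{equation}\label{var}
\lambda':=\E|Z'|^2=\lambda-j_0\log2+O(1),
\end{equation}
with an absolute implied constant. For large $j_0$, we can thus write $Z=Z'+Z''$ with $Z''$ an independent centered Gaussian of bounded variance. A second-order expansion gives $|\E\varphi(Z)-\E\varphi(Z')|\leq C\E v^4(Z')\leq Cb$.
\end{proof}

\subsubsection{A polynomial majorant}

For $j_0\leq j\leq J$, define the mollifier
\[
M_j(w)=\prod_{l=j}^J\sum_{\nu<k_l}\frac{(-P_l(w))^\nu}{\nu!}.
\]

\begin{proposition}\label{window}
Let $G$ be either a nonnegative polynomial among the products described in Section 3.1.3, or $G=|\zeta_*(w)M_j(w)-1|^2$ with $w$ as in Lemma \ref{transfer}. Let $G'$ be any function of $(x_p)_{p>y_J}$. Then, under each of $\E_T$ and $\E_X$,
\[
\E[v^4(S)G]\leq C\big(b\|G'\|_2+\|G-G'\|_2+T^{-1/20}\big).
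\]
\end{proposition}

\begin{proof}
Let $\Omega=v^2*\kappa$ and $Q_j=\mathcal T_j\Omega$. By \eqref{smooth} and Lemma \ref{taylor},
\begin{equation}\label{Q}
|Q_j-\Omega(S_j)|\leq C_0\Omega(S_j)\Big\{\prod_{l=j}^J(1+r_l)-1\Big\},
\end{equation}
where $C_0$ is absolute. Define
\[
B_{j_0}=1,\qquad B_j=(1+|S-S_j|^4)\frac{|P_{j-1}|^2}{k_{j-1}^2}\quad(j>j_0),\qquad H=\sum_{j=j_0}^{J+1}Q_j^2B_j.
\]
Then $H$ is a nonnegative polynomial. We claim that $v^4(S)\leq CH$ on $\T$.

Given $x\in\T$, let $j\in[j_0,J+1]$ be the least index such that $|P_l|\leq k_l/10$ for all $j\leq l\leq J$. For these $l$ we have $r_l\leq8(1+k_l^4)(e/10)^{k_l}$. So \eqref{Q} gives $Q_j\geq\Omega(S_j)/2\geq cv^2(S_j)$ when $j_0$ is large. If $j>j_0$, then also $|P_{j-1}|>k_{j-1}/10$. In either case,
\[
v^4(S)\leq(1+|S-S_j|)^4v^4(S_j)\leq CQ_j^2B_j,
\]
which proves the claim.

Next, Lemma \ref{transfer} gives $\E_T[HG]\leq\E_X[HG]+CT^{-1/20}$. For the second type of $G$, expand the square and apply \eqref{onesided} to the nonnegative polynomial $|M_j(w)|^2H$. It remains to bound $\E_X[HG]$.

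By \eqref{hoef}, $\|B_j\|_r\leq C_rj^72^{-j/2}$. By \eqref{Q}, $|Q_j|\leq Cv^2(S_j)\Lambda$. Hence $\|H\|_2\leq C$, and
\[
H\leq C\Lambda'^2\sum_{j=j_0}^Jv^4(S_j)B_j+H'',\qquad
H''=C(\Lambda^2-\Lambda'^2)\sum_{j=j_0}^JB_j+C\Lambda^2B_{J+1}.
\]
We have $\|H''\|_2\leq CL^{-1/4}\leq Cb$ by \eqref{blow}.
For $j\leq J$, the variables $\Lambda'$, $B_j$, $S_j-P_J$ and $G'$ depend only on the primes above $y_J$. Conditioning on those primes and using Lemma \ref{model}, we get
\[
\E_X[\Lambda'^2v^4(S_j)B_j|G'|]\leq Cb\,\E_X[\Lambda'^2B_j|G'|]\leq Cb\,j^72^{-j/2}\|G'\|_2.
\]
So $\E_X[H|G'|]\leq Cb\|G'\|_2$. Finally, $\E_X[H|G-G'|]\leq C\|G-G'\|_2$.
\end{proof}

In particular, taking $G=\Lambda$ and $G'=\Lambda'$, we obtain under both laws
\begin{equation}\label{basic}
\E v^4(S)\leq\E[v^4(S)\Lambda]\leq Cb.
\end{equation}

\subsubsection{Approximating $\log\zeta$ by the prime sum}

Let $U$ be uniform on $[0,1]$ and independent of $\tau$, and put
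\[
\widetilde W=\log\zeta\big(\tfrac12+i(\tau+U/L)\big).
\]
The extra shift serves to average the logarithmic singularities at the zeros. When $\Gamma=\C$, so that $v\equiv1$, the next result is essentially the moment estimate of \citet{Se46} and \citet{Ts84}. The new point is that it survives the insertion of the weight $v^4(S)$, whose mean can be as small as $1/\lambda$.

\begin{proposition}\label{approx}
We have $\E_T\big[v^4(S)(1+|\widetilde W-S|)^q\big]\leq Cb$.
\end{proposition}

\begin{proof}
Let $a_j=4^j/L$, and let $J_1$ be the least $j$ with $a_j\geq4$. Then $j_0<J_1<J$. Define
\begin{align*}
D_j&=\{w:\ \Re w\geq\tfrac12-1/\log y_j,\ |w-\tfrac12|\leq7a_j\},&&j_0\leq j\leq J,\\
R_j&=\{w:\ a_j/2\leq\Re w-\tfrac12\leq2a_j,\ |\Im w|\leq5a_j\},&&j_0\leq j<J_1.
\end{align*}
Given $\tau$, call the index $j$ \emph{bad} if
\begin{equation}\label{bad1}
\sup_{w\in D_j}|P_j(w)|>k_j/10,
\end{equation}
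or if $j<J_1$ and
\begin{equation}\label{bad2}
\sup_{w\in R_j}\big(|\zeta_*(w)M_j(w)-1|+|P_j(w)|\big)>1/10.
\end{equation}

\medskip\noindent\emph{Step 1: bad indices are rare.} We show that
\begin{equation}\label{rare}
\E_T[v^4(S)1\{j\text{ is bad}\}]\leq Cb\,2^{-5qj}.
\end{equation}

Let $m=20q$, and let $D_j^+$ be the $(1/\log y_j)$-neighborhood of $D_j$. By subharmonicity, the indicator of \eqref{bad1} is at most
\[
Ck_j^{-2m}(\log y_j)^2\int_{D_j^+}|P_j(w)|^{2m}\,d^2w.
\]
The area of $D_j^+$ is at most $Ca_j^2$, and $(a_j\log y_j)^2=4^j$. Apply Proposition \ref{window} to $G=|P_j(w)|^{2m}$, with $G'=G$ if $j<J$ and $G'=0$ if $j=J$. By \eqref{hoef} and \eqref{blow}, $\E_T[v^4(S)G]\leq Cbj^{m+1}$ in both cases. So \eqref{bad1} contributes at most $Cb\,4^jj^{m+1}2^{-10qj}$, which is acceptable.

Now let $j<J_1$. By subharmonicity on discs of radius $a_j/4$, the indicator of \eqref{bad2} is at most a constant times the mean value of
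\[
|\zeta_*(w)M_j(w)-1|^2+|P_j(w)|^2
\]
over the $(a_j/4)$-neighborhood of $R_j$. Fix $w$ in this neighborhood. It lies in the range of Lemma \ref{transfer}, and $\Re w\geq\frac12+a_j/4$. Under $\E_X$ we have the factorization into independent factors
\[
\zeta_*(w)M_j(w)=\prod_{p>y_j}(1-x_pp^{-w})^{-1}\prod_{l=j}^J(1+\eta_l),
\]
where $1+\eta_l$ collects the Euler factors and the factor of $M_j$ belonging to $\mathcal P_l$.
The prime powers omitted from $P_l(w)$ have sum $O(2^{-k_l/2})$. Also,
\begin{equation}\label{exp}
\Big|e^z\sum_{\nu<k}\frac{(-z)^\nu}{\nu!}-1\Big|\leq e^{2|z|}\frac{|z|^k}{k!}.
\end{equation}
So \eqref{rem} gives $\|\eta_l\|_4\leq C2^{-k_l/2}$.
By Chebyshev's bound for the number of primes and partial summation,
\[
\sum_{p>y_{j+1}}p^{-1-a_j/2}\leq C\exp(-2^{j-2}).
\]
Hoeffding's inequality, applied to $P_j(w)$ and to the logarithm of the product over $p>y_j$, then gives
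\[
\|P_j(w)\|_4+\Big\|\prod_{p>y_j}(1-x_pp^{-w})^{-1}-1\Big\|_4\leq C\exp(-2^{j-3}).
\]
Thus $\zeta_*(w)M_j(w)=F(1+\eta_J)$, where $F$ depends only on the primes above $y_J$ and $\|F-1\|_4\leq C2^{-5qj}$.
Apply Proposition \ref{window} first with $G=G'=|P_j(w)|^2$, and then with $G=|\zeta_*(w)M_j(w)-1|^2$ and $G'=|F-1|^2$. The contribution of \eqref{bad2} is at most
\[
C\big(b\,2^{-5qj}+2^{-k_J/2}+T^{-1/20}\big).
\]
Since $2^j\leq L$ and $k_J\geq L^{3/16}$, this proves \eqref{rare}.

\medskip\noindent\emph{Step 2: a bound for fixed $\tau$.} Suppose that $j<J_1$ and that no index $l\geq j$ is bad. Writing $\E_U$ for the expectation over $U$ alone, we show that
\begin{equation}\label{det}
\big(\E_U|\widetilde W-S_j|^q\big)^{1/q}\leq Cj4^j.
\end{equation}

Let $j\leq l<J_1$. Then $R_l\subset D_{l'}$ for all $l'\geq l$. For $|z|\leq k/10$, the right side of \eqref{exp} is at most $e^{-k}$. So $|M_le^{S_l}-1|\leq1/10$ on $R_l$ when $j_0$ is large. As \eqref{bad2} fails, $\zeta_*$ has no zero in $R_l$, and the principal logarithm
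\[
g_l(w)=\operatorname{Log}\big(\zeta_*(w)e^{-S_l(w)}\big)
\]
satisfies $|g_l|\leq\frac12$ there.

On the part of the line $\Im w=U/L$ in $R_l$, we therefore have $\log\zeta_*=S_l+g_l+2\pi in_l$ for some integer $n_l$.
For $l=J_1-1$, the right endpoint has $\Re w\geq\frac52$. There $|\log\zeta_*|$ and $|S_l|$ are at most $\log\zeta(\frac52)<\frac12$, so $n_l=0$.
At the common point of the segments in $R_l$ and $R_{l+1}$, we have $|S_l-S_{l+1}|=|P_l|\leq1/10$, so $n_l=n_{l+1}$. Hence $n_j=0$.

Put $a=a_j$. On the half-disc $\{\Re w\geq\frac12,\ |w-\frac12|\leq6a\}$, Cauchy's estimate and the failure of \eqref{bad1} give
\[
|S_j'(w)|\leq\sum_{l\geq j}k_l\log y_l\leq CL.
\]
Let $t=\tau+U/L$, which is almost surely not the ordinate of a zero. Let $s_1=\frac12+it$ and $s_0=s_1+a$. The point $s_0-i\tau$ is at distance at least $a/2$ from the boundary of $R_j$, so $|g_j'(s_0-i\tau)|\leq C/a\leq CL$. Since $aL=4^j$, we obtain
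\begin{equation}\label{right}
|\log\zeta(s_0)-S_j|\leq C4^j,\qquad\Big|\frac{\zeta'}\zeta(s_0)\Big|\leq CL.
\end{equation}

We now move from $s_0$ to $s_1$. Write a zero as $\rho=\frac12+\epsilon+i(t-\delta)$. If $\epsilon>a/2$, then $a_l/2\leq\epsilon\leq2a_l$ for some $j\leq l<J_1$. As $R_l$ contains no zero of $\zeta_*$, it follows that $|\delta|\geq5a_l-1/L\geq2\epsilon$. The zeros are symmetric under $\epsilon\mapsto-\epsilon$, so every zero satisfies
\begin{equation}\label{cone}
\epsilon^2\leq\tfrac14(a^2+\delta^2).
\end{equation}
The mean of $\Re\frac1{s_0-\rho}$ over a zero and its reflection is
\[
\frac{a(a^2-\epsilon^2+\delta^2)}{((a-\epsilon)^2+\delta^2)((a+\epsilon)^2+\delta^2)}\geq\frac{ca}{a^2+\delta^2}.
\]
By \eqref{had} and \eqref{right}, we conclude that
\begin{equation}\label{count}
\sum_\rho\frac{a^2}{a^2+\delta^2}\leq CaL=C4^j.
\end{equation}
Integrating the second formula in \eqref{had} twice along the segment from $s_0$ to $s_1$ gives
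\[
\log\zeta(s_1)-\log\zeta(s_0)+a\frac{\zeta'}\zeta(s_0)
=\sum_\rho\Big\{\operatorname{Log}\frac{s_1-\rho}{s_0-\rho}+\frac a{s_0-\rho}\Big\}+O(1).
\]
If $|\delta|\geq2a$, the summand is $O(a^2/\delta^2)$. If $|\delta|<2a$, then \eqref{cone} gives $a/2\leq|s_0-\rho|\leq Ca$ and $|\delta|\leq|s_1-\rho|\leq Ca$. So the summand is $O(1+\log(2a/|\delta|))$. With \eqref{right} and \eqref{count}, this yields
\[
|\widetilde W-S_j|\leq C4^j+C\sum_{|\gamma-\tau|\leq3a}\log^+\frac{2a}{|\tau+U/L-\gamma|}.
\]
By \eqref{count}, the last sum has $O(4^j)$ terms. Each has $L^q$ norm $O(1+\log(aL))=O(j)$ with respect to $U$. Minkowski's inequality proves \eqref{det}.

\medskip\noindent\emph{Step 3: summation.} Let $j^*\in[j_0,J+1]$ be the least $j$ such that no index $l\geq j$ is bad. Put $\widehat S_j=S-S_j$ for $j<J_1$, and $\widehat S_j=S$ for $j\geq J_1$. On $\{j^*=j\}$,
\[
\E_U(1+|\widetilde W-S|)^q\leq C\big((j4^j)^q+|\widehat S_j|^q\big).
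\]
For $j<J_1$ this is \eqref{det}. For $j\geq J_1$ it follows from \eqref{crude}, which gives $(\E_U|\widetilde W|^q)^{1/q}\leq CL\log L\leq Cj4^j$.

Apply Proposition \ref{window} to $G=|\widehat S_j|^{2q}$, with $G'=G$ for $j<J_1$ and $G'=0$ otherwise. In the second case $\lambda\leq Cj$, so \eqref{hoef} and \eqref{blow} give in both cases
\[
\E_T[v^4(S)|\widehat S_j|^{2q}]\leq Cbj^{3q+1}.
\]
If $j^*=j>j_0$, then $j-1$ is bad. We use the Cauchy--Schwarz inequality with the weight $v^4(S)$, together with \eqref{basic} and \eqref{rare}, to get
\[
\E_T\big[v^4(S)(1+|\widetilde W-S|)^q\big]\leq Cb+Cb\sum_{j>j_0}\big(2^{-5qj}j^{3q+1}2^{4qj}\big)^{1/2}\leq Cb.\qedhere
\]
\end{proof}

\subsubsection{The expansion and the final bound}

Take $\Gamma=\partial A$ and $q=4$. The laws of $\tau$ and $\tau+U/L$ differ by at most $1/(TL)$ in total variation, so we may replace $W$ by $\widetilde W$. If exactly one of $\widetilde W$ and $S$ lies in $A$, then $|\widetilde W-S|\geq\dist(S,\Gamma)$. Hence Proposition \ref{approx} gives
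\begin{equation}\label{f1}
|\P(\widetilde W\in A)-\E_T1_A(S)|\leq\E_T\big[v^4(S)(1+|\widetilde W-S|)^4\big]\leq Cb.
\end{equation}

Let $\varphi=1_A*\kappa$. The function $1_A$ is constant on the open disc with center $z$ and radius $\dist(z,\Gamma)$. Also $\int D^\ell\kappa=0$ for $\ell\geq1$. Therefore
\[
|\varphi-1_A|\leq Cv^4,\qquad|D^\ell\varphi|\leq Cv^4\quad(\ell\geq1).
\]
By the first inequality and \eqref{basic}, we may replace $1_A$ by $\varphi$ in both $\E_T1_A(S)$ and $\E1_A(Z)$, at a cost $Cb$. By the second inequality and Lemma \ref{taylor},
\[
|\varphi(S)-\mathcal T_{j_0}\varphi|\leq Cv^4(S)\Lambda.
\]
The expectations of $\mathcal T_{j_0}\varphi$ under the two laws agree up to $O(T^{-1/20})$, by Lemma \ref{transfer}. So \eqref{basic} gives
\begin{equation}\label{f2}
|\E_T\varphi(S)-\E_X\varphi(S)|\leq Cb.
\end{equation}
Lemma \ref{model} gives $|\E_X\varphi(S)-\E\varphi(Z)|\leq Cb$. Adding this to \eqref{f1} and \eqref{f2} proves the theorem.\qed

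\subsection{Proof of Theorem \ref{t2}}

Since $\Wass_q$ increases with $q$, we may assume that $q\geq2$ is an integer. Take $j_0$ large enough that also $k_{j_0}\geq q$ and $y_{j_0}\leq T^{1/(2q)}$. Write $\pi_\theta(z)=\Re(e^{-i\theta}z)$. We join the laws of $\pi_\theta(W)$ and $\pi_\theta(Z)$ by a chain of laws, each within $O(1)$ of the next in $\Wass_q$.

The variables $W$ and $\widetilde W$ can be coupled to agree outside an event of probability at most $1/(TL)$. By \eqref{crude}, their $L^{2q}$ norms are $O(L^2)$. So the first step costs $O(1)$. Proposition \ref{approx} with $\Gamma=\C$ gives $\E_T|\widetilde W-S|^q\leq C$, which is the second step.

An ideal metric requires exact agreement of moments, which we arrange next. Let $\tau'=\tau+\sqrt T\,\xi$, where $\xi$ is the real part of an independent variable with density $\kappa$. Let $\E'$ denote expectation with $x_p=p^{-i\tau'}$. The laws of $\tau$ and $\tau'$ differ by $O(T^{-1/2})$ in total variation, and $|S|\leq Cy_{j_0}$. So passing from $\E_T$ to $\E'$ costs $O(1)$ in $\Wass_q$. The characteristic function of $\xi$ vanishes outside $[-\frac12,\frac12]$. Hence
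\begin{equation}\label{exact}
\E'[x_m\bar x_n]=\E_X[x_m\bar x_n]\quad\text{whenever }mn\leq T^{1/100}.
\end{equation}

Let $f\in\mathcal F_q$. Fix a real Schwartz function $\chi$ on $\mathbb R$ whose Fourier transform is supported in $[-\frac12,\frac12]$ and equals $1$ near the origin. Its moments of positive order vanish, so Taylor's formula gives $|f*\chi-f|\leq C$. For $\ell\geq q$,
\[
|(f*\chi)^{(\ell)}|\leq\int|\chi^{(\ell-q)}|\leq C,
\]
uniformly in $\ell$. Apply Lemma \ref{taylor} to $\varphi=(f*\chi)\circ\pi_\theta$ with a constant weight. This gives
\[
|f(\pi_\theta(S))-\mathcal T_{j_0}\varphi|\leq C\Lambda\quad\text{on }\T.
\]
All monomials of $\mathcal T_{j_0}\varphi$ and $\Lambda$ are covered by \eqref{exact}, whatever the size of their coefficients. Therefore
\[
|\E'f(\pi_\theta(S))-\E_Xf(\pi_\theta(S))|\leq C\,\E_X\Lambda\leq C.
\]
The two laws of $\pi_\theta(S)$ are thus within $O(1)$ in $\mathcal Z_q$. By Lemma \ref{rio}, they are within $O(1)$ in $\Wass_q$.

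Under $\E_X$, the variable $\pi_\theta(S)$ is a sum of independent centered terms bounded by $Cp^{-1/2}$. Its variance is $\lambda'/2$, with $\lambda'$ as in \eqref{var}. By Lemma \ref{bob}, its $\Wass_q$ distance from $N(0,\lambda'/2)$ is at most
\[
C\sqrt{\lambda'}\Big(\lambda'^{-(q+2)/2}\sum_pp^{-(q+2)/2}\Big)^{1/q}\leq C.
\]
Finally, $\Wass_q(N(0,\lambda'/2),N(0,\lambda/2))\leq C$. The triangle inequality and division by $\sqrt{\lambda/2}$ complete the proof.\qed

\subsection{Proof of Corollaries \ref{c1} and \ref{c2}}

For a convex set $A$ with nonempty boundary, the Gaussian shell estimate (see Section 3 of \citet{BR76}) gives
\[
\P(\dist(z+Z,\partial A)\leq r)\leq Cr/\sqrt\lambda
\]
for all $z\in\C$ and $r>0$. Integrating against $4(1+r)^{-5}dr$ shows that $b(\partial A)\leq C/\sqrt\lambda$. Corollary \ref{c1} follows from Theorem \ref{t1}.

The density of $Z$ is $(\pi\lambda)^{-1}e^{-|z|^2/\lambda}$. If $A$ is a disc of radius $R\geq1$, then
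\[
b(\partial A)\leq\frac1{\pi\lambda}\int_\C v^4(z)\,d^2z\leq\frac{CR}\lambda.
\]
This proves \eqref{local}, and the asymptotic formula follows. If $|z|\leq\sqrt\lambda$ and $R\leq\sqrt\lambda$, the main term in \eqref{local} lies between $e^{-4}R^2/\lambda$ and $R^2/\lambda$. It exceeds twice the error term once $R$ is a large absolute constant.\qed

\subsection{Proof of Proposition \ref{sharp}}

Littlewood's lemma (see Section 9.15 of \citet{Ti86}) gives
\[
\E\Re W=2\pi\mu_T+O(L/T).
\]
Let $V=\Re W/\sqrt{\lambda/2}$. By Theorem \ref{t2}, there is a coupling with $N\sim N(0,1)$ such that $\E|V-N|^2\leq C/\lambda$. In particular $\E V^2\leq C$. For every $M>0$, the Cauchy--Schwarz and Chebyshev inequalities give
\begin{align*}
|\E V|&\leq\int_{\mathbb R}|\P(V\leq x)-\P(N\leq x)|\,dx\\
&\leq2Md_T+\E\big[|V-N|\,1\{\max(|V|,|N|)>M\}\big]\leq2Md_T+\frac C{M\sqrt\lambda}.
\end{align*}
Optimizing over $M$ yields $|\E V|\leq C(d_T/\sqrt\lambda)^{1/2}$. Multiplying by $\sqrt{\lambda/2}$ proves the proposition.\qed

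\end{document}
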